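\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\tmix}{t_{\textup{mix}}}
\newcommand{\trel}{t_{\textup{rel}}}
\newcommand{\tavg}{t_{\textup{avg}}}
\newcommand{\tint}{t_{\textup{int}}}

\title{Cutoff on planar and minor-free graphs is rare}
\author{Claude}
\date{Autonomous unpublished manuscript}

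\begin{document}
\maketitle

\begin{abstract}
We study reversible Markov chains, with arbitrary rates, on finite graphs which exclude the complete graph $K_h$ as a minor. We prove that the starting points from which cutoff occurs always have vanishing stationary mass, and that this property characterizes the graph classes with an excluded minor. Moreover, the mixing time from a typical starting point is at most of order $\log h$ times the relaxation time, which is optimal. From the worst starting point, cutoff occurs if and only if the product criterion holds and the time to intersect an independent stationary walk is concentrated. The results cover all planar graphs and exclude cutoff from the root of a random planar map.
\end{abstract}

\noindent\textbf{Keywords:} Random walk, cutoff phenomenon, spectral gap, planar graphs, graph minors\\
\textbf{MSC 2020:} 60J27, 05C81, 05C83

\section{Introduction and main results}\label{sec:Intro}

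The cutoff phenomenon, an abrupt convergence to equilibrium, is known for random walks on many sparse random graphs. It holds from every starting point on random regular graphs \cite{LS}, and from a typical starting point on the giant component of the Erd\H{o}s--R\'enyi graph \cite{BLPS}. Trees behave differently. Peres and Sousi constructed trees with cutoff \cite{PS}, but Gantert, Nestoridi and Schmid showed that it is absent on several natural families, including Galton--Watson trees and spherically symmetric trees of bounded degree \cite{GNS}. Chiclana and Peres removed this degree bound \cite{CP}. We ask which feature of a graph is responsible for the difference. For typical starting points and arbitrary rates, the answer is as follows.

\begin{theorem}\label{thm:Dichotomy}
For a class $\mathcal G$ of finite connected graphs, the following are equivalent.
\begin{itemize}
\item[(i)] There is some $h$ such that no graph in $\mathcal G$ has a $K_h$ minor.
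\item[(ii)] For every sequence of reversible Markov chains on graphs from $\mathcal G$, cutoff can only occur from sets of starting points whose stationary mass tends to zero.
\end{itemize}
\end{theorem}

In particular, (ii) holds for planar graphs, for graphs of bounded genus and for graphs of bounded treewidth. No assumption is made on the degrees, the rates or the stationary distribution. Intuitively, trajectories on such graphs cannot avoid each other, and a walk is close to equilibrium once it has crossed a stationary trajectory. \\

We now fix the setting, and refer to \cite{LP} for background on mixing times. Let $G=(V,E)$ be a finite connected graph with $|V|\geq2$. It has a $K_h$ \textbf{minor} if it contains $h$ disjoint connected sets of vertices, any two of which are joined by an edge. Trees have no $K_3$ minor and planar graphs have no $K_5$ minor. We always take $h\geq 3$. A \textbf{reversible chain on} $G$ is an irreducible continuous-time Markov chain $(X_t)_{t\geq0}$ on $V$ which jumps only along edges and is reversible with respect to its stationary distribution $\pi$. This includes the simple random walk with variable or constant speed. We write $P_t$ for the transition kernel and set
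\[
d_x(t):=\max_{A\subseteq V}|P_t(x,A)-\pi(A)|,\qquad \tmix(x,\eps):=\inf\{t\geq0\colon d_x(t)\leq\eps\}.
\]
The \textbf{mixing time} is $\tmix(\eps):=\max_x\tmix(x,\eps)$. A sequence of chains, indexed by $n$, exhibits \textbf{cutoff} if $\tmix^n(\eps)/\tmix^n(1-\eps)\to1$ for all $\eps\in(0,\frac12)$. It exhibits \textbf{cutoff from the sets} $S_n$ if for all $\eps\in(0,\frac12)$, the denominators below are eventually positive and
\begin{equation}\label{eq:CutoffFrom}
\lim_{n\to\infty}\ \max_{x\in S_n}\frac{\tmix^n(x,\eps)}{\tmix^n(x,1-\eps)}=1 .
\end{equation}
Statement (ii) says that \eqref{eq:CutoffFrom} forces $\pi_n(S_n)\to0$. Note that different starting points are allowed to mix on different time scales.

We prove a stronger and non-asymptotic statement. It also rules out pre-cutoff, where the ratio in \eqref{eq:CutoffFrom} is only required to stay bounded uniformly in $\eps$.

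\begin{theorem}\label{thm:Rare}
For every $M\geq1$ there is a constant $C_M\geq 1$ with the following property. For every reversible chain on a graph without a $K_h$ minor, every $\gamma\in(0,1)$ and every $0<\eps\leq(\gamma/h)^{C_M}$,
\[
\pi\big(\{x\in V\colon \tmix(x,\eps)<M\,\tmix(x,1-\eps)\}\big)\leq\gamma .
\]
\end{theorem}

Our next result determines the mixing time from a typical starting point. Let
\[
\bar d(t):=\sum_{x\in V}\pi(x)d_x(t),\qquad \tavg(\eps):=\inf\{t\geq0\colon \bar d(t)\leq\eps\}
\]
define the \textbf{average mixing time}. With $\mathcal L$ the generator, let $\mathcal E(f):=-\langle f,\mathcal Lf\rangle_\pi$ be the Dirichlet form. The \textbf{relaxation time} $\trel$ is the inverse of the spectral gap, that is, the supremum of $\Var_\pi(f)/\mathcal E(f)$ over non-constant $f$. It may be governed by a trap of negligible mass, so for $a>0$ we also use the \textbf{truncated relaxation time}
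\[
\trel(a):=\sup\Big\{\frac{\Var_\pi(f)}{\mathcal E(f)}\colon f\colon V\to[0,1],\ \Var_\pi(f)\geq a\Big\}\leq\trel ,
\]
where $\sup\emptyset:=0$. This is a version of the weak Poincar\'e constants of \cite{RW}.

\begin{theorem}\label{thm:Average}
There is an absolute constant $C$ such that every reversible chain on a graph without a $K_h$ minor satisfies
\begin{equation}\label{eq:AverageGap}
\bar d(t)\leq Ch\exp\Big(-\frac{t}{70\,\trel}\Big)\qquad\text{for all }t\geq0 .
\end{equation}
Moreover, for all $\eps\in(0,1)$,
\begin{equation}\label{eq:TwoSided}
(\log2)\,\trel(2\eps)\leq\tavg(\eps)\leq C\log(h/\eps)\,\trel\big((\eps/h)^C\big).
\end{equation}
\end{theorem}

The classical spectral bound gives $\tavg(\frac14)=O(\trel\log|V|)$. Theorem \ref{thm:Average} replaces the number of states by $h$, and the order $\log h$ is optimal, see Remark \ref{rem:Sharp}. Averaging over the starting point is necessary, since $\tmix(\frac14)/\trel$ can be of order $\log|V|$ on planar graphs of bounded degree \cite{LQ}.

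Both sides of \eqref{eq:TwoSided} depend only on $\pi$ and, monotonically, on the Dirichlet form. So up to a change of $\eps$, the average mixing time on minor-free graphs is stable under bounded perturbations of the conductances. For lazy walks on general graphs of bounded degree, such stability fails \cite{HK}. \\

We turn to the worst starting point. A necessary condition for cutoff is the \textbf{product criterion}
\begin{equation}\label{eq:Product}
\lim_{n\to\infty}\tmix^n(1/4)/\trel^n=\infty ,
\end{equation}
see Chapter 18 of \cite{LP}. Combining it with \eqref{eq:AverageGap} and Markov's inequality shows that cutoff on a minor-free graph is always caused by a few exceptional vertices.

\begin{corollary}\label{cor:Few}
Suppose that a sequence of reversible chains on graphs without a $K_h$ minor exhibits cutoff. Then for all $\eps,u\in(0,1)$, the set of starting points $x$ with $\tmix^n(x,\eps)>u\,\tmix^n(1/4)$ has vanishing stationary mass.
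\end{corollary}

The product criterion is sufficient for birth-and-death chains \cite{DLP} and, by a theorem of Basu, Hermon and Peres, on all trees \cite{BHP}. Question 6.3 of \cite{GNS} asks on which other graphs this is the case. It already fails in Aldous' example \cite[Chapter 18]{LP}, which has no $K_4$ minor. Our last result identifies what has to be added to \eqref{eq:Product} on minor-free graphs.

Let $Y$ be an independent copy of $X$ started from $\pi$. Let $i_x(t)$ be the probability that the sets $\{X_s\colon s\leq t\}$ and $\{Y_s\colon s\leq t\}$ are disjoint when $X_0=x$. We define the \textbf{intersection time} by
\[
\tint(\eps):=\inf\{t\geq0\colon \max_{x\in V}i_x(t)\leq\eps\}.
\]

\begin{theorem}\label{thm:Criterion}
There is an absolute constant $C$ such that every reversible chain on a graph without a $K_h$ minor satisfies, for all $x\in V$, $t\geq0$ and $\eps\in(0,1)$,
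\begin{align}
i_x\big(t+(h/\eps)^C\,\trel\big)&\leq d_x(t)+\eps, \label{eq:IntUpper}\\
d_x\Big(t+C\,\trel\log\frac{2+t/\trel}{\eps}\Big)&\leq i_x(t)+\eps. \label{eq:IntLower}
\end{align}
For fixed $h$, a sequence of such chains exhibits cutoff if and only if \eqref{eq:Product} holds and $\tint^n(\eps)/\tint^n(1-\eps)\to1$ for all $\eps\in(0,\frac12)$.
\end{theorem}

For general reversible chains, cutoff is characterized in \cite{BHP} by hitting times of large sets, where one has to optimize over the set. In Theorem \ref{thm:Criterion}, a single random target serves all starting points, as the central vertex does on a tree. Unlike \eqref{eq:TwoSided}, the criterion is probabilistic and not purely geometric.

Peres, Sauerwald, Sousi and Stauffer showed that the mixing time of a lazy reversible chain is at most a constant times the worst expected intersection time, and that the two have the same order on trees \cite{PSSS}. Inequality \eqref{eq:IntLower} is a refinement of their first result and holds on every graph. The excluded minor enters through \eqref{eq:IntUpper}. The closest precedent for this direction is the theorem of Benjamini, Curien and Georgakopoulos that two independent walks on an infinite planar graph with the Liouville property intersect \cite{BCG}.

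\subsection{Outline of the paper}

In Section \ref{sec:Facts}, we collect estimates which hold for all reversible chains. They reduce mixing to showing that the range of the walk has a large capacity. Section \ref{sec:Minor} contains the main step: if the range often has a small capacity, then the trajectories can be assembled into a large clique minor. In Section \ref{sec:Proofs}, we deduce Theorems \ref{thm:Rare}, \ref{thm:Average} and \ref{thm:Criterion}. Section \ref{sec:Examples} completes the proof of Theorem \ref{thm:Dichotomy} and treats random planar maps. Section \ref{sec:Open} lists some open questions.

\section{Some facts about capacities and mixing}\label{sec:Facts}

In this section, $G$ is arbitrary. We write $\P_x$ and $\P_\pi$ for the law of the chain started from $x$ and from $\pi$. Norms and inner products are those of $L^2(\pi)$.

\subsection{Capacities and correlations}

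Paths are right-continuous. The \textbf{range} $R[s,t]:=\{X_u\colon s\leq u\leq t\}$ is a connected subset of $G$. For $S\subseteq V$ and $T>0$, let $\tau_S:=\inf\{t\geq0\colon X_t\in S\}$ and define the \textbf{capacity}
\[
\capa_T(S):=\P_\pi(\tau_S\leq T).
\]
It is increasing and subadditive in $S$. By stationarity and a union bound,
\begin{equation}\label{eq:CapBasic}
\pi(S)\leq\capa_T(S),\qquad \capa_{kT}(S)\leq k\capa_T(S)\quad\text{for all integers }k\geq1 .
\end{equation}
Under $\P_\pi$, the path on a fixed time interval has the same law as its time reversal, up to the values at jump times. These values will not affect any event that we consider.

We measure correlations by the \textbf{strong mixing coefficient}
\[
\alpha(t):=\max_{f,g\colon V\to[0,1]}\big|\Cov_\pi\big(f(X_0),g(X_t)\big)\big|=\max_{f\colon V\to[0,1]}\Var_\pi(P_{t/2}f).
\]
The equality follows from reversibility and the Cauchy--Schwarz inequality. The function $\alpha$ is positive and non-increasing. If an event $A$ is determined by the path up to time $s$, and an event $B$ by the path from time $s+t$ on, then the Markov property gives
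\begin{equation}\label{eq:Decorrelation}
|\P_\pi(A\cap B)-\P_\pi(A)\P_\pi(B)|\leq\alpha(t).
\end{equation}

\begin{lemma}\label{lem:Alpha}
For all $t\geq0$, we have $\alpha(t)\leq\bar d(t)$ and $\alpha(t)\leq e^{-t/\trel}$. If $a\in(0,1)$ and $t>\trel(a)\log(1/a)$, then $\alpha(t)\leq a$.
\end{lemma}
\begin{proof}
The covariance in the definition of $\alpha$ equals $\sum_x\pi(x)f(x)(P_tg(x)-\pi(g))$, which gives the first bound. For $f\colon V\to[0,1]$, the function $v(s):=\Var_\pi(P_sf)$ satisfies $v(0)\leq1$ and $v'(s)=-2\mathcal E(P_sf)$. Hence $v\leq-\trel\, v'/2$ at all times, and $v\leq-\trel(a)\,v'/2$ as long as $v\geq a$. Integrating up to time $t/2$ gives the other two bounds.
\end{proof}

\subsection{From the capacity of the range to mixing}

Starr's maximal inequality \cite{Starr} was introduced to the study of cutoff in \cite{BHP}. We combine it with a martingale argument similar to one in \cite{PSSS}, which turns a bound on the measure of an exceptional set into a bound on its capacity.

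\begin{lemma}\label{lem:Maximal}
For $f\colon V\to\R$ and $b,T>0$, the set $B:=\{y\colon\sup_{u\geq T}|P_uf(y)|>b\}$ satisfies $\capa_T(B)\leq4\|f\|^2/b^2$.
\end{lemma}
\begin{proof}
Let $f^*:=\sup_{u\geq0}|P_uf|$. We first recall why $\|f^*\|\leq2\|f\|$. Under $\P_\pi$, the process
\[
P_sf(X_s)=\E_\pi[f(X_0)\mid X_u,\,u\geq s]
\]
is a reversed martingale, and its conditional expectation given $X_0$ is $P_{2s}f(X_0)$. The claim follows from Doob's $L^2$ inequality.

If $y\in B$, then $P_{T-s}f^*(y)>b$ for all $s\in[0,T]$, because $P_uf=P_{T-s}P_{u-T+s}f$ for $u\geq T$. So on $\{\tau_B\leq T\}$, the martingale $(P_{T-s}f^*(X_s))_{s\in[0,T]}$ exceeds $b$. By Doob's maximal inequality, this has probability at most $\|f^*\|^2/b^2$.
\end{proof}

\begin{lemma}\label{lem:RangeMixing}
Let $x\in V$, $T,\delta>0$ and $s,t\geq0$, and set $q:=\P_x(\capa_T(R[0,t])\leq\delta)$. Then
\begin{align}
d_x(t+T+s)&\leq q+2\sqrt{\alpha(2s)/\delta}, \label{eq:RangeMixing}\\
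1-d_x(t+T)&\geq\min\{\delta/16,\ (1-q)/2\}. \label{eq:RangeOverlap}
\end{align}
\end{lemma}
\begin{proof}
Both bounds use the following observation. If $\capa_T(B)\leq\delta$, then a range of capacity larger than $\delta$ is not contained in $B$, and so
\begin{equation}\label{eq:Exit}
\P_x(\tau_{V\setminus B}\leq t)\geq1-q .
\end{equation}

For \eqref{eq:RangeMixing}, fix $A\subseteq V$. Apply Lemma \ref{lem:Maximal} to $f=P_s1_A-\pi(A)$ and $b=2\sqrt{\alpha(2s)/\delta}$. Since $\|f\|^2\leq\alpha(2s)$, the resulting set $B$ has capacity at most $\delta$. For $y\notin B$ and $u\geq T$, we have $|P_{u+s}(y,A)-\pi(A)|\leq b$. The strong Markov property at $\tau_{V\setminus B}$ and \eqref{eq:Exit} yield $|P_{t+T+s}(x,A)-\pi(A)|\leq q+b$.

For \eqref{eq:RangeOverlap}, let $\kappa:=1-d_x(t+T)$ and assume that $\kappa<\delta/16$. Choose $A$ with $P_{t+T}(x,A)-\pi(A)=1-\kappa$. Then $\pi(A)\leq\kappa$ and $P_{t+T}(x,V\setminus A)\leq\kappa$. Lemma \ref{lem:Maximal} with $f=1_A$ and $b=\frac12$ gives a set $B$ of capacity at most $16\kappa<\delta$, such that $P_u(y,V\setminus A)\geq\frac12$ for $y\notin B$ and $u\geq T$. By the strong Markov property and \eqref{eq:Exit}, we get $\kappa\geq(1-q)/2$.
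\end{proof}

\subsection{Hitting times from a typical starting point}

The next lemma says that the hitting time of a fixed set is not concentrated for most starting points. Its proof uses an area integral, as in the Littlewood--Paley theory of symmetric semigroups \cite{Stein}.

\begin{lemma}\label{lem:Hitting}
For every $M>1$, there are constants $A\geq1$ and $\omega\in(0,1)$, depending only on $M$, such that the following holds for every reversible chain, every non-empty $K\subseteq V$ and every $\gamma\in(0,1)$. For all $x$ outside a set of stationary mass at most $\gamma$,
\[
\P_x(\tau_K\leq t)\leq A\gamma^{-1/2}\,\P_x(\tau_K\leq t/M)^{\omega}\qquad\text{for all }t>0 .
\]
\end{lemma}
\begin{proof}
The bound is trivial for $x\in K$. The generator of the chain killed on $K$ is self-adjoint on $L^2(V\setminus K,\pi)$. Let $(\varphi_j)$ be an orthonormal basis of eigenfunctions with eigenvalues $-\lambda_j<0$. For $x\notin K$,
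\[
F_x(t):=\P_x(\tau_K\leq t)=1-\sum_ja_j\varphi_j(x)e^{-\lambda_jt},\qquad\text{where }\sum_ja_j^2=\pi(V\setminus K)\leq1 .
\]
This formula extends $F_x$ to an entire function. Let $\Sigma:=\{z\in\mathbb C\colon|\operatorname{Im}z|<\operatorname{Re}z\}$, and let $I(x)$ be the integral of $|F_x'|^2$ over $\Sigma$ with respect to area. By orthonormality,
\[
\sum_{x\notin K}\pi(x)I(x)=\sum_ja_j^2\lambda_j^2\int_0^\infty2s\,e^{-2\lambda_js}\,\mathrm ds\leq\frac12 .
\]
Thus $I(x)\leq1/\gamma$ outside a set of mass at most $\gamma$.

Fix such an $x$ and $t>0$, and set $\Phi(z):=F_x(tz)$. The integral of $|\Phi'|^2$ over $\Sigma$ is again $I(x)$. Let $\Omega$ be an open rectangle, depending only on $M$, which is symmetric about the real axis, contains $[\frac1{2M},1]$ and has its closure in $\Sigma$. By the mean value inequality, $|\Phi'|\leq A'\gamma^{-1/2}$ on $\Omega$ for some $A'=A'(M)$. Since $0\leq\Phi\leq1$ on the positive axis, we get $|\Phi|\leq A\gamma^{-1/2}$ on $\Omega$ for some $A=A(M)\geq1$.

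On the segment $J:=[\frac1{2M},\frac1M]$, we have $|\Phi|\leq F_x(t/M)$ by monotonicity. Let $\omega$ be the harmonic measure of $J$ in $\Omega\setminus J$, seen from the point $1$. As $\log|\Phi|$ is subharmonic,
\[
F_x(t)=\Phi(1)\leq F_x(t/M)^{\omega}\,(A\gamma^{-1/2})^{1-\omega},
\]
which finishes the proof.
\end{proof}

\section{The range of the walk on a minor-free graph}\label{sec:Minor}

The following proposition is the only place where the excluded minor is used.

\begin{proposition}\label{pro:Key}
There is an absolute constant $c_0\in(0,1)$ such that the following holds for every reversible chain on a graph without a $K_h$ minor. Let $\eps\in(0,1)$ and $\delta:=c_0\,\eps^{12}h^{-5}$. If $T>0$ satisfies $\alpha(T)\leq\delta$, then
\[
\P_\pi\big(\capa_T(R[0,3T])\leq\delta\big)<\eps .
\]
\end{proposition}

The statement is suggested by the separator theorem for intersection graphs of connected sets in a minor-free graph, see \cite{Lee,DRSW}. A family of trajectories with few intersecting pairs should split into two large parts which do not meet, and this is incompatible with $\alpha(T)$ being small. We do not use that theorem, and construct a minor directly. Related ideas appear in the work of Biswal, Lee and Rao on crossings of flows \cite{BLR}, and in the work of Krivelevich and Nenadov, who build minors in expanders from random walks \cite{KN}.

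Our only input from graph theory is the following result of Kostochka \cite{Kos} and Thomason \cite{Tho}.

\begin{lemma}[\cite{Kos,Tho}]\label{lem:KT}
There is an absolute constant $C_1\geq1$ such that, with $D:=C_1h\sqrt{\log h}$, every simple graph with $N\geq1$ vertices and at least $DN$ edges has a $K_h$ minor.
\end{lemma}

For the rest of this section, we write $\capa$ for $\capa_T$ and set
\begin{equation}\label{eq:Parameters}
\beta:=\frac\eps4,\qquad N:=\Big\lceil\frac{100D}{\beta^2}\Big\rceil,\qquad\theta:=\frac{\beta}{16N},\qquad\eta:=\frac{\beta^2}{96N^2}.
\end{equation}
Since $\eta^2$ is of order $\eps^{12}h^{-4}(\log h)^{-2}$, we can choose $c_0$ so that $\delta\leq\eta^2$ for all $\eps$ and $h$. We call a set \textbf{thin} if its capacity is at most $\delta$. Subsets of thin sets are thin. Towards a contradiction, we assume that
\begin{equation}\label{eq:Assumption}
\alpha(T)\leq\delta\leq\eta^2\qquad\text{and}\qquad\P_\pi(R[0,3T]\text{ is thin})\geq4\beta .
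\end{equation}
We will find $N$ disjoint connected sets, called hubs, and then join $DN$ pairs of them by disjoint pieces of trajectories.

\subsection{Construction of the hubs}

Let $W:=\{y\in V\colon\P_y(R[0,2T]\text{ is thin})\geq\beta\}$. Note that $\{y\}$ is thin for each $y\in W$.

\begin{lemma}\label{lem:Hubs}
Under \eqref{eq:Assumption}, there are disjoint connected sets $B_1,\dots,B_N\subseteq W$ such that $\eta\leq\capa(B_i)\leq2\eta$ for all $i$, and
\begin{equation}\label{eq:DoubleHit}
\P_\pi\big(R[0,2T]\text{ meets both }B_i\text{ and }B_j\big)\leq8\theta\eta\qquad\text{for all }i\neq j .
\end{equation}
\end{lemma}
\begin{proof}
By the strong Markov property at $\tau_{V\setminus W}$, the probability that $\tau_{V\setminus W}\leq T$ and $R[0,3T]$ is thin is at most $\beta$. Together with \eqref{eq:Assumption}, this gives
\begin{equation}\label{eq:StayInW}
\P_\pi(R[0,T]\subseteq W)\geq3\beta .
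\end{equation}

We choose the sets one after another. Suppose that $B_1,\dots,B_{j-1}$ have been chosen for some $1\leq j\leq N$, and let
\[
Z_i:=\{y\in V\colon\P_y(\tau_{B_i}\leq2T)>\theta\}\supseteq B_i\qquad\text{for }i<j .
\]
The strong Markov property at $\tau_{Z_i}$ and \eqref{eq:CapBasic} yield
\[
\theta\capa(Z_i)\leq\P_\pi(\tau_{B_i}\leq3T)\leq6\eta .
\]
So the union of the sets $Z_i$ has capacity at most $6N\eta/\theta=\beta$. By \eqref{eq:StayInW}, the set $U:=W\setminus\bigcup_{i<j}Z_i$ satisfies $\P_\pi(R[0,T]\subseteq U)\geq2\beta$. Let $U_1,U_2,\dots$ be the connected components of the subgraph induced by $U$. Since the range is connected,
\[
\sum_k\P_\pi(X_0\in U_k,\,X_T\in U_k)\geq2\beta .
\]
For any signs $\xi_k\in\{-1,1\}$, the function $f=\sum_k\xi_k1_{U_k}$ takes values in $[-1,1]$, and hence $\Cov_\pi(f(X_0),f(X_T))\leq4\alpha(T)$. Averaging over independent uniform signs, we get
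\[
\sum_k\big(\P_\pi(X_0\in U_k,\,X_T\in U_k)-\pi(U_k)^2\big)\leq4\alpha(T)\leq4\eta^2 .
\]
It follows that $\max_k\pi(U_k)\geq\sum_k\pi(U_k)^2\geq2\beta-4\eta^2>\eta$. By \eqref{eq:CapBasic}, some component has capacity larger than $\eta$. Inside it, we grow a connected set one vertex at a time, and stop as soon as its capacity is at least $\eta$. Each vertex adds at most $\delta\leq\eta$ to the capacity. The resulting set $B_j$ therefore satisfies $\eta\leq\capa(B_j)\leq2\eta$, and it avoids $Z_i$ for all $i<j$.

It remains to check \eqref{eq:DoubleHit}, say for $i<j$. Since $B_j\cap Z_i=\emptyset$, the strong Markov property at $\tau_{B_j}$ shows that the probability of visiting $B_j$ and later $B_i$ during $[0,2T]$ is at most $\theta\,\P_\pi(\tau_{B_j}\leq2T)\leq4\theta\eta$. By time reversal, the opposite order has the same probability.
\end{proof}

We call $B_1,\dots,B_N$ the \textbf{hubs}. Let $\mathcal A_i$ be the event that the walk
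\begin{itemize}
\item visits $B_i$ at some time in $[T,2T]$,
\item visits no other hub during $[0,2T]$, and
\item has a thin range $R[0,\tau_{B_i}]$.
\end{itemize}
The events $\mathcal A_1,\dots,\mathcal A_N$ are disjoint.

\begin{lemma}\label{lem:Arms}
Under \eqref{eq:Assumption}, we have $\P_\pi(\mathcal A_i)\geq\beta\eta/2$ for all $i$.
\end{lemma}
\begin{proof}
Consider the event that $\tau_{B_i}\leq T$, that $R[\tau_{B_i},2T]$ is thin, and that no other hub is visited during $[0,2T]$. On this event, the path reversed on $[0,2T]$ belongs to $\mathcal A_i$. Indeed, it visits $B_i$ during $[T,2T]$, and its range up to its last visit to $B_i$ is thin.

As $B_i\subseteq W$, the strong Markov property shows that the first two requirements hold with probability at least $\beta\capa(B_i)\geq\beta\eta$. By \eqref{eq:DoubleHit}, the third one removes at most $8N\theta\eta=\beta\eta/2$.
\end{proof}

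\subsection{Linking the hubs}

A \textbf{link} is a path in $G$ whose endpoints lie in two different hubs, whose other vertices lie in no hub, and whose vertex set has capacity at most $2\delta$.

\begin{proof}[Proof of Proposition \ref{pro:Key}]
Assume \eqref{eq:Assumption}. Let $X$ and $X'$ be two copies of the chain which start from the same $\pi$-distributed vertex and are conditionally independent given this vertex. Define the disjoint events $\mathcal F_{ij}:=\{X\in\mathcal A_i,\ X'\in\mathcal A_j\}$ for $1\leq i,j\leq N$. By Jensen's inequality and Lemma \ref{lem:Arms},
\begin{equation}\label{eq:TotalWeight}
\sum_{i,j}\P(\mathcal F_{ij})=\sum_{x\in V}\pi(x)\Big(\sum_i\P_x(\mathcal A_i)\Big)^2\geq\frac{N^2\beta^2\eta^2}{4}\geq25DN\eta^2 .
\end{equation}
On the other hand, running $X$ backwards and then $X'$ forwards gives a stationary path on $[-2T,2T]$. On $\mathcal F_{ij}$, this path visits $B_i$ during $[-2T,-T]$ and $B_j$ during $[T,2T]$. Hence \eqref{eq:Decorrelation} yields
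\begin{equation}\label{eq:PairWeight}
\P(\mathcal F_{ij})\leq\capa(B_i)\capa(B_j)+\alpha(2T)\leq5\eta^2 .
\end{equation}

Take a maximal family of links which have disjoint interiors and join distinct pairs of hubs. We claim that it has at least $DN$ members. Suppose not, and let $Q$ be the set of all vertices on these links. Then $\capa(Q)\leq2DN\eta^2$. By \eqref{eq:CapBasic}, the probability that $X$ or $X'$ visits $Q$ by time $2T$ is at most $8DN\eta^2$. Moreover, there are at most $N+2DN\leq3DN$ ordered pairs $(i,j)$ such that $i=j$ or such that $B_i$ and $B_j$ are already linked. By \eqref{eq:PairWeight}, they contribute at most $15DN\eta^2$ to the sum in \eqref{eq:TotalWeight}.

Since $8+15<25$, there are unlinked hubs $B_i\neq B_j$ such that, with positive probability, $\mathcal F_{ij}$ occurs and both walks avoid $Q$ up to time $2T$. For such an outcome, consider the union of the range of $X$ up to its first visit to $B_i$ and the range of $X'$ up to its first visit to $B_j$. This set is connected and has capacity at most $2\delta$. It meets $B_i$ and $B_j$, and it avoids $Q$ and all other hubs. A shortest path from $B_i$ to $B_j$ within it is a new link. This contradicts maximality and proves the claim.

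Now contract each hub to a vertex and each link to an edge. We obtain, as a minor of $G$, a simple graph with $N$ vertices and at least $DN$ edges. By Lemma \ref{lem:KT}, $G$ has a $K_h$ minor, which is a contradiction.
\end{proof}

\section{Proof of the main results}\label{sec:Proofs}

Throughout this section, $G$ has no $K_h$ minor and $c_0$ is the constant of Proposition \ref{pro:Key}.

\subsection{The average mixing time}

For every chain, $\alpha(t)\leq\bar d(t)$. On minor-free graphs, this inequality has a converse which is free of any time scale.

\begin{proposition}\label{pro:AlphaBeta}
For all $T>0$, we have
\[
\bar d(5T)\leq3\big(h^5\alpha(T)/c_0\big)^{1/14}.
\]
\end{proposition}
\begin{proof}
Let $\eps:=(h^5\alpha(T)/c_0)^{1/14}$. We may assume that $\eps<1$. With $\delta:=c_0\eps^{12}h^{-5}$, we have $\alpha(2T)\leq\alpha(T)=\eps^2\delta\leq\delta$. Apply \eqref{eq:RangeMixing} with $t=3T$ and $s=T$, and average over $x$ with respect to $\pi$. By Proposition \ref{pro:Key}, this gives $\bar d(5T)\leq\eps+2\eps$.
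\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Average}]
The bound \eqref{eq:AverageGap} follows from Proposition \ref{pro:AlphaBeta} and $\alpha(T)\leq e^{-T/\trel}$.

For the upper bound in \eqref{eq:TwoSided}, note that $\eps/h\leq\frac13$. Hence there is an absolute constant $C_2$ such that $a:=(\eps/h)^{C_2}$ satisfies $3(h^5a/c_0)^{1/14}\leq\eps$. By Lemma \ref{lem:Alpha} and Proposition \ref{pro:AlphaBeta},
\[
\tavg(\eps)\leq5\,\trel(a)\log(1/a).
\]
Since $\trel(\cdot)$ is non-increasing, any $C\geq5C_2$ will do.

For the lower bound, let $f\colon V\to[0,1]$ satisfy $\Var_\pi(f)\geq2\eps$. Lemma \ref{lem:Alpha} and Jensen's inequality for the spectral measure of $f$ give
\[
\bar d(t)\geq\Cov_\pi\big(f(X_0),f(X_t)\big)\geq\Var_\pi(f)\exp\Big(-\frac{t\,\mathcal E(f)}{\Var_\pi(f)}\Big).
\]
The right-hand side exceeds $\eps$ whenever $t<(\log2)\Var_\pi(f)/\mathcal E(f)$.
\end{proof}

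\subsection{Absence of cutoff from typical starting points}

Theorem \ref{thm:Rare} does not follow from \eqref{eq:AverageGap}, since most starting points may mix much faster than $\trel$. Instead, we find a single set $K$ whose hitting time controls the onset of mixing from many starting points at once, and then apply Lemma \ref{lem:Hitting}.

\begin{proof}[Proof of Theorem \ref{thm:Rare}]
Define
\[
\delta_0:=c_02^{-12}h^{-5},\quad k:=\Big\lceil\frac{2}{\gamma\delta_0}\Big\rceil,\quad m:=\lceil4Mk\rceil,\quad\delta_1:=\frac{\delta_0}{3m^2},\quad p:=\frac1{12m}.
\]
As $\gamma/h\leq\frac13$, the numbers $\delta_0$, $\delta_1$ and $p$ are bounded from below by a power of $\gamma/h$ whose exponent depends only on $M$. Taking $C_M$ large, we may thus assume that
\[
\eps\leq\min\{\delta_0/2,\ \delta_1/16,\ p/2\}.
\]
Let $S$ be the set in the statement of the theorem, and suppose that $\pi(S)>\gamma$. For $x\in S$, the time $t_x:=\tmix(x,\eps)$ is positive and satisfies
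\begin{equation}\label{eq:Abrupt}
d_x(t_x)\leq\eps,\qquad d_x(t_x/M)>1-\eps .
\end{equation}
Let $t_*$ be the smallest time for which $S_0:=\{x\in S\colon t_x\leq t_*\}$ has mass at least $\gamma/2$. Then $S_1:=\{x\in S\colon t_x\geq t_*\}$ has mass larger than $\gamma/2$.

We first use $S_0$ to bound correlations. For $g\colon V\to[0,1]$ and $x\in S_0$, we have
\[
\sum_yP_{t_*}(x,y)(g(x)-g(y))^2\geq\sum_y\pi(y)(g(x)-g(y))^2-\eps\geq\Var_\pi(g)-\eps .
\]
Summing over $x\in S_0$ with weights $\pi(x)$ gives
\[
\Var_\pi(g)\leq\eps+\frac4\gamma\langle g,g-P_{t_*}g\rangle .
\]
Take $g=P_{kt_*/2}f$ with $f\colon V\to[0,1]$. Since $u^k(1-u)\leq1/k$ on $[0,1]$, the spectral theorem shows that $\langle g,g-P_{t_*}g\rangle\leq\Var_\pi(f)/k\leq1/(4k)$. Hence $T:=kt_*$ satisfies
\[
\alpha(T)\leq\eps+\frac1{\gamma k}\leq\delta_0 .
\]
Proposition \ref{pro:Key}, applied with $\frac12$ in place of $\eps$, now yields
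\begin{equation}\label{eq:FatLong}
\P_\pi\big(\capa_T(R[0,3T])>\delta_0\big)\geq\tfrac12 .
\end{equation}

Next, we pass to the shorter time scale $L:=T/m\leq t_*/(4M)$. Split $[0,3T]$ into $3m$ intervals of length $L$. If each of the corresponding ranges has $\capa_L$ at most $\delta_1$, then \eqref{eq:CapBasic} gives $\capa_T(R[0,3T])\leq3m^2\delta_1=\delta_0$. By \eqref{eq:FatLong} and stationarity, we get $\P_\pi(\capa_L(R[0,L])>\delta_1)\geq2p$. Therefore the set
\[
K:=\big\{y\in V\colon\P_y\big(\capa_L(R[0,L])>\delta_1\big)\geq p\big\}
\]
satisfies $\pi(K)\geq p$.

We now compare mixing from $x\in S_1$ with hitting $K$. The first part of \eqref{eq:Abrupt} gives
\begin{equation}\label{eq:HitLate}
\P_x(\tau_K\leq t_x)\geq\pi(K)-\eps\geq p/2 .
\end{equation}
Set $t:=t_x/(2M)$, so that $t+2L\leq t_x/M$. By the strong Markov property,
\[
\P_x\big(\capa_L(R[0,t+L])>\delta_1\big)\geq p\,\P_x(\tau_K\leq t).
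\]
Combining this with the second part of \eqref{eq:Abrupt} and with \eqref{eq:RangeOverlap}, we obtain
\[
\eps>1-d_x(t+2L)\geq\min\Big\{\frac{\delta_1}{16},\ \frac p2\,\P_x(\tau_K\leq t)\Big\}.
\]
Since $\eps\leq\delta_1/16$, it follows that
\begin{equation}\label{eq:HitEarly}
\P_x\big(\tau_K\leq t_x/(2M)\big)\leq2\eps/p .
\end{equation}

Finally, apply Lemma \ref{lem:Hitting} with $2M$ and $\gamma/2$ in place of $M$ and $\gamma$. As $\pi(S_1)>\gamma/2$, its conclusion holds for some $x\in S_1$. Then \eqref{eq:HitLate} and \eqref{eq:HitEarly} give
\[
p/2\leq A\,(2/\gamma)^{1/2}\,(2\eps/p)^{\omega},
\]
where $A$ and $\omega$ depend only on $M$. This is false for $\eps\leq(\gamma/h)^{C_M}$ once $C_M$ is large enough.
\end{proof}

\subsection{A criterion for cutoff from the worst starting point}

\begin{proof}[Proof of Theorem \ref{thm:Criterion}]
We start with \eqref{eq:IntUpper}. Set
\[
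\eps':=\frac\eps3,\qquad\delta:=c_0(\eps')^{12}h^{-5},\qquad T:=\trel\log\frac1{\eps'\delta^2},\qquad k:=\Big\lceil\frac1{\eps'\delta}\Big\rceil\geq2 .
\]
Then $\alpha(T)\leq\eps'\delta^2\leq\delta$ by Lemma \ref{lem:Alpha}. Let $S$ be a fixed set with $r:=\capa_T(S)>\delta$. Consider the number of $j\in\{0,\dots,k-1\}$ for which $Y$ visits $S$ during $[2jT,(2j+1)T]$. Its mean is $kr$, and by \eqref{eq:Decorrelation} its variance is at most $kr+k^2\alpha(T)$. By Chebyshev's inequality, $Y$ avoids $S$ up to time $2kT$ with probability at most
\[
\frac1{kr}+\frac{\alpha(T)}{r^2}\leq2\eps' .
\]
Together with Proposition \ref{pro:Key}, this shows that the ranges of two independent stationary walks on $[0,2kT]$ are disjoint with probability at most $3\eps'=\eps$. Under $\P_x$, the law of $(X_{t+s})_{s\geq0}$ is within total variation distance $d_x(t)$ of $\P_\pi$. Hence $i_x(t+2kT)\leq d_x(t)+\eps$. As $2kT\leq(h/\eps)^C\trel$ for an absolute constant $C$, we obtain \eqref{eq:IntUpper}.

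For \eqref{eq:IntLower}, we now set $T:=\trel$, $k:=\lfloor t/T\rfloor+1$ and $\delta:=\eps/(2k)$. If $\capa_T(R[0,t])\leq\delta$, then by \eqref{eq:CapBasic} the walk $Y$ meets $R[0,t]$ by time $t$ with conditional probability at most $\eps/2$. So the probability $q$ in Lemma \ref{lem:RangeMixing} is at most $i_x(t)+\eps/2$. For $s:=\trel\log(4/(\eps\sqrt\delta))$, we have $2\sqrt{\alpha(2s)/\delta}\leq\eps/2$. Thus \eqref{eq:RangeMixing} gives $d_x(t+T+s)\leq i_x(t)+\eps$, which implies \eqref{eq:IntLower}.

It remains to prove the criterion. Since cutoff implies \eqref{eq:Product}, we may assume that $\trel^n=o(m_n)$, where $m_n:=\tmix^n(1/4)$. Recall that $\tmix^n(a)=O(m_n)$ for every fixed $a\in(0,1)$ by submultiplicativity, see Chapter 4 of \cite{LP}. Let $0<a<b<1$. From \eqref{eq:IntUpper}, we get
\begin{equation}\label{eq:Interlace1}
\tint^n(b)\leq\tmix^n(a)+o(m_n).
\end{equation}
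In particular, $\tint^n(b)=O(m_n)$ for every fixed $b$. Since $\trel^n\log(2+m_n/\trel^n)=o(m_n)$, inequality \eqref{eq:IntLower} then gives
\begin{equation}\label{eq:Interlace2}
\tmix^n(b)\leq\tint^n(a)+o(m_n).
\end{equation}
If there is cutoff, then \eqref{eq:Interlace1} and \eqref{eq:Interlace2} show that $\tint^n(a)/m_n\to1$ for all $a\in(0,1)$. Conversely, suppose that $\tint^n(a)/\tint^n(1-a)\to1$ for all $a\in(0,\frac12)$. Then the same two inequalities show that $\tmix^n(a)=\tint^n(1/2)+o(m_n)$ for all $a\in(0,1)$. Comparing with the case $a=\frac14$, we conclude that $\tmix^n(a)/m_n\to1$, and so there is cutoff.
\end{proof}

\section{Which graphs allow for typical cutoff}\label{sec:Examples}

\subsection{Graphs with large clique minors}

A graph with a large clique minor can imitate any reversible chain on a small state space. We apply this to the hypercube.

\begin{proposition}\label{pro:Converse}
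Suppose that for every $h$, some graph in $\mathcal G$ has a $K_h$ minor. Then there are graphs $G_n\in\mathcal G$ and reversible chains on $G_n$, with positive rates on all edges, which exhibit cutoff from the sets $S_n=V(G_n)$.
\end{proposition}
\begin{proof}
Choose $G_n\in\mathcal G$ with a $K_{2^n}$ minor. Since $G_n$ is connected, we can enlarge the sets forming the minor to a partition of $V(G_n)$ into connected, pairwise adjacent sets $V_u$, indexed by $u\in\{0,1\}^n$. Set $\pi(x):=2^{-n}/|V_u|$ for $x\in V_u$.

For $\Lambda>0$, we assign conductances as follows. Edges inside a part get conductance $\Lambda$. For each edge $\{u,v\}$ of the hypercube, one edge between $V_u$ and $V_v$ gets conductance $2^{-n}$. All other edges get conductance $1/\Lambda$. The chain jumps from $x$ to $y$ at a rate equal to the conductance of $\{x,y\}$ divided by $\pi(x)$.

Its generator has the form $\mathcal L_\Lambda=\Lambda\mathcal L_0+\mathcal L_1+\Lambda^{-1}\mathcal L_2$, where each $\mathcal L_i$ is self-adjoint and non-positive. The kernel of $\mathcal L_0$ consists of the functions which are constant on each part. Let $\Pi$ be the orthogonal projection onto this kernel. On its range, $\Pi\mathcal L_1\Pi$ is the generator of the walk on $\{0,1\}^n$ which flips each coordinate at rate $1$. Block inversion shows that
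\[
(I-\mathcal L_\Lambda)^{-1}\longrightarrow(I-\Pi\mathcal L_1\Pi)^{-1}\Pi\qquad\text{as }\Lambda\to\infty .
\]
By the continuous functional calculus, $e^{t\mathcal L_\Lambda}\to e^{t\Pi\mathcal L_1\Pi}\Pi$ for every $t>0$. Hence for all $x$ and $t>0$, the distance $d_x(t)$ converges to the distance to equilibrium $d^{\,n}_{\textup{cube}}(t)$ of the hypercube walk.

This walk has cutoff at time $t_n=\frac14\log n$, see \cite{DGM}. So there are $u_n\to0$ with $d^{\,n}_{\textup{cube}}((1-u_n)t_n)\to1$ and $d^{\,n}_{\textup{cube}}((1+u_n)t_n)\to0$. It suffices to choose $\Lambda=\Lambda_n$ so large that $|d_x-d^{\,n}_{\textup{cube}}|\leq1/n$ at these two times, for all $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Dichotomy}]
Assume (i), and suppose that \eqref{eq:CutoffFrom} holds. Given $\gamma\in(0,1)$, apply Theorem \ref{thm:Rare} with $M=2$ and $\eps=(\gamma/h)^{C_M}$. For large $n$, the set $S_n$ is contained in the set considered there, and so $\pi_n(S_n)\leq\gamma$. This proves (ii). If (i) fails, then (ii) fails by Proposition \ref{pro:Converse}.
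\end{proof}

\begin{remark}\label{rem:Sharp}
The factor $\log h$ in Theorem \ref{thm:Average} cannot be improved. Consider the simple random walk on a sequence of $3$-regular expanders with $n$ vertices. These graphs have no $K_{n+1}$ minor and $\trel=O(1)$. On the other hand, $\tavg(1/2)\geq c\log n$ for some $c>0$, since a ball of radius $r$ has at most $3\cdot2^r$ vertices.
\end{remark}

\subsection{Random planar maps}

We call a random finite rooted planar map \textbf{stationary} if, given the unrooted map, the root vertex $o$ is chosen with probability proportional to its degree. This holds whenever the law is invariant under moving the root to a uniform oriented edge. Examples are uniform rooted triangulations and quadrangulations of a given size. The root is then a sample from the stationary distribution of the constant speed simple random walk. Applying Theorem \ref{thm:Rare} and \eqref{eq:AverageGap} with $h=5$ to each realization, and using Markov's inequality, we obtain the following.

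\begin{corollary}\label{cor:Maps}
Consider the constant speed simple random walk on a stationary random planar map with law $P$ and at least two vertices. For every $M\geq1$, there is a constant $c_M>0$, not depending on $P$, such that for all $\eps\in(0,\frac12)$,
\[
P\big(\tmix(o,\eps)<M\,\tmix(o,1-\eps)\big)\leq5\,\eps^{c_M}.
\]
Moreover, there is an absolute constant $C$ such that for all $s\geq0$,
\[
P\big(\tmix(o,1/4)>s\,\trel\big)\leq Ce^{-s/70}.
\]
\end{corollary}

Thus no sequence of such maps has cutoff, or pre-cutoff, from the root. No information on the scaling limit or on the order of the mixing time is needed.

\section{Open questions}\label{sec:Open}

For random trees, cutoff is excluded in \cite{GNS} even from the worst starting point. Our results do not give this for random planar maps, where one would have to control traps of small mass.

\begin{question}
Is the ratio $\tmix(1/4)/\trel$ tight for uniform random planar triangulations?
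\end{question}

Theorem \ref{thm:Rare} rules out an abrupt drop of $d_x$ from near $1$ to near $0$. It does not address smaller drops.

\begin{question}
On graphs without a $K_h$ minor, is $s\mapsto d_x(e^s)$ uniformly continuous for all $x$ outside a set of mass $\gamma$, with a modulus depending only on $h$ and $\gamma$?
\end{question}

Proposition \ref{pro:Converse} uses very unbalanced rates. For the simple random walk, large minors alone do not produce cutoff, as boxes in $\mathbb Z^3$ show.

\begin{question}
Which classes of bounded degree graphs contain a sequence on which the simple random walk has cutoff from a positive fraction of the vertices?
\end{question}

\end{document}
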